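# Resurgence of topological recursion for quadratic differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the genus expansion of topological recursion on the spectral curve of a quadratic differential with simple zeros and no simple poles, on any compact Riemann surface. We prove that the expansion is resurgent. If the differential has a pole, the expansion is Borel summable in every direction without saddle connections. We compute the Stokes automorphism in every direction. For disjoint saddle connections it is the dilogarithm formula conjectured by Iwaki and Mariño, with the BPS indices as Stokes constants. We deduce the large genus asymptotics of the free energies to all orders. The proof turns Eynard's intersection formula into a convergent Fredholm determinant.

## 1. Introduction

### 1.1 The problem and previous results

Eynard [1] expressed the invariants of an arbitrary spectral curve as integrals over moduli spaces of coloured stable curves. This describes each free energy $F_g$. The series $\sum\hbar^{2g-2}F_g$ diverges in general, and three conjectures describe how it should be summed.

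1. Its Borel transform continues endlessly, with singularities at periods of $y\,dx$ (see [4]).
2. It is Borel summable when there is no saddle connection ([5, Conjecture 5.2], [6, Conjecture 2.3(i)]).
3. Its Stokes automorphisms are given by a dilogarithm formula whose coefficients are BPS indices ([7, 8]; see also [9]).

See [10] for a recent survey. Borel summability is still taken as an assumption even for the elliptic curves of Painlevé I [8, 11].

The best previous results that I know are as follows.

- For general spectral curves, Borot, Eynard and Giacchetto [12] proved a $(2g)!$ upper bound. So the Borel transform converges in some disc.
- For the genus zero curves of hypergeometric type, $F_g$ is given by Bernoulli numbers. Iwaki and Kidwai [13] used this to find the Borel sums and their relation to BPS indices.
- The preprint [14] proves Borel summability for particular curves attached to formal solutions of the Painlevé equations.
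- Large genus asymptotics are known for particular genus zero curves, notably those of $\psi$-class intersection numbers [15] and Weil–Petersson volumes [16].

We treat all three conjectures for quadratic differentials, with no restriction on the genus.

### 1.2 Setting

Let $X$ be a compact connected Riemann surface. Let $\varphi$ be a meromorphic quadratic differential on $X$ with $b\ge1$ zeros, all simple, and no simple poles. Let $\pi:\Sigma\to X$ be the double cover on which $\lambda=\sqrt\varphi$ is single valued, with involution $\sigma$ and genus $r$. We identify each zero $a$ of $\varphi$ with its preimage.

Fix any symplectic basis $A_j,B_j$ of $H_1(\Sigma,\mathbb Z)$. Let $v_j$ be the normalized holomorphic differentials, $\Pi$ the period matrix, and $\omega_{0,2}$ the $A$-normalized Bergman kernel. The topological recursion [1, 2] is
$$\omega_{g,n+1}(p_0,I)=\sum_a\operatorname*{Res}_{p\to a}\frac{\int_{\sigma p}^p\omega_{0,2}(p_0,\cdot)}{4\lambda(p)}\Big[\omega_{g-1,n+2}(p,\sigma p,I)+{\sum}'\omega_{g_1,1+|I_1|}(p,I_1)\,\omega_{g_2,1+|I_2|}(\sigma p,I_2)\Big].$$
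The inner sum is over $g_1+g_2=g$ and $I_1\sqcup I_2=I$, omitting terms with $\omega_{0,1}$. For $g\geq2$ put
$$F_g=\omega_{g,0}=\frac1{2-2g}\sum_a\operatorname*{Res}_a\Phi_a\,\omega_{g,1},\qquad \Phi_a=\int_a\lambda .$$

For $\alpha,\beta\in\mathbb C^r$ we study the formal series
$$F=\sum_{g\ge2}\hbar^{2g-2}F_g,\qquad \mathcal Z(\alpha)=\exp\Big(\pi i\,\alpha\cdot\Pi\alpha+\sum_{2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\oint_{\alpha\cdot B}\!\!\cdots\!\oint_{\alpha\cdot B}\omega_{g,n}\Big),$$
$$\tau(\alpha,\beta)=\sum_{\nu\in\alpha+\mathbb Z^r}e^{2\pi i\nu\cdot\beta}\mathcal Z(\nu).$$
Thus $\mathcal Z(0)=e^F$, and $\mathcal Z(\alpha)$ is the normalized partition function with filling fractions shifted by $\hbar\alpha$. The series $\tau$ is the partition function of Eynard and Mariño [17]. Its coefficients are entire in $(\alpha,\beta)$.

Lengths are measured in the flat metric $2|\lambda|$, which is complete on the complement of the poles. A *trajectory of direction $\theta$* is a curve in $X$ along which $e^{-i\theta}\lambda$ is real. A *saddle connection* is a trajectory with both ends at zeros and no zero in its interior. There are finitely many of bounded length.

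The preimage of a saddle connection $e$ of direction $\theta$ is a closed curve $\gamma_e$. We orient it so that
$$\zeta_e:=-\oint_{\gamma_e}\lambda=e^{i\theta}\operatorname{length}(e).$$
Replacing $\theta$ by $\theta+\pi$ reverses the orientation. Write $[\gamma_e]=m_e\cdot A+n_e\cdot B$. Put $\Omega_e=1$ if the ends of $e$ are distinct and $\Omega_e=-1$ if $e$ is a loop. Finally put
$$x_e=(-1)^{m_e\cdot n_e}e^{2\pi i(m_e\cdot\alpha-n_e\cdot\beta)}e^{-\zeta_e/\hbar},\qquad P_e=2\pi i\,m_e\cdot\alpha+n_e\cdot\partial_\alpha,\qquad \Lambda_e=\frac{\zeta_e}\hbar-P_e .$$

### 1.3 Results

The Borel transform of a Laurent series $f=\sum f_n\hbar^n$ is $\hat f(\zeta)=\sum_{n\ge1}f_n\zeta^{n-1}/(n-1)!$. Let $\mathcal P(L)$ be the finite set of sums $\pm\zeta_{e_1}\pm\dots\pm\zeta_{e_k}$ with $k\ge0$ and $\sum|\zeta_{e_i}|\le L$.

**Theorem A.** Let $f$ be $F$, $\mathcal Z(\alpha)$ or $\tau(\alpha,\beta)$.

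1. The series $\hat f$ converges near $0$. It continues along each ray up to the first period $\zeta_e$ on that ray, and along the whole ray if there is none.
2. If $\varphi$ has a pole and no saddle connection of direction $\theta$, then $f$ is Borel summable in direction $\theta$.
3. The series $f$ is resurgent. That is, for each $L$ there is a finite set such that $\hat f$ continues along every path from $0$ of length less than $L$ that afterwards avoids this set. For $\mathcal Z$ and $\tau$ one may take $\mathcal P(L)$.

Now fix $\theta$. Three trajectories of direction $\theta$ leave each zero; we call them *prongs*. Let $h^+$ and $h^-$ be the counterclockwise and clockwise neighbours of a prong $h$. If $h$ begins a saddle connection $e$, let $\bar h$ be the prong at the other end and put $Y_h=-\Omega_ex_e$. Define convergent power series in the $x_e$ by
$$s_h=1+y_{h^+},\qquad y_h=Y_hs_{\bar h},\qquad d_e=1+s_hy_h=1+Y_hs_hs_{\bar h},\tag{1}$$
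where $y_h=0$ if $h$ does not begin a saddle connection.

**Theorem B.** For every configuration of saddle connections of direction $\theta$, the Stokes automorphism is
$$\mathfrak S_\theta\,\tau(\alpha,\beta)=e^{\mathcal W}\,\tau(\alpha',\beta'),\tag{2}$$
expanded in powers of the $x_e$, where
$$\alpha'=\alpha-\sum_e\frac{n_e\log d_e}{2\pi i},\qquad \beta'=\beta-\sum_e\frac{m_e\log d_e}{2\pi i},$$
$$\mathcal W=\int_0^\hbar\Big(\frac1{2\pi i}\sum_e\frac{\zeta_e}\hbar\,\partial_\hbar\log d_e-2\pi i\,\beta'\cdot\partial_\hbar\alpha'\Big)d\hbar .$$
If these saddle connections are pairwise disjoint, then
$$\mathfrak S_\theta\,\mathcal Z=\exp\Big(\sum_e\frac{\Omega_e}{2\pi i}\big[\Lambda_e\log(1-e^{-\Lambda_e})-\operatorname{Li}_2(e^{-\Lambda_e})\big]\Big)\mathcal Z.\tag{3}$$

Formula (3) is the Iwaki–Mariño formula [8], up to the convention for the direction of crossing. The Stokes constant is $1$ for a saddle connection between distinct zeros, $-2$ for a cylinder bounded by two loops, and $-1$ for a loop around a double pole. These are the BPS indices of [13, 23].

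**Theorem C.** Suppose $\varphi$ has a saddle connection, and let $\ell$ be the minimal length of one. Define $a_{e,k}$ by
$$\sum_{k\ge0}a_{e,k}\,(\hbar/\zeta_e)^{k-1}=\frac{(1+\Lambda_e)e^{P_e}\mathcal Z}{\mathcal Z}\Big|_{\alpha=0}.$$
For every $N$, as $g\to\infty$,
$$F_g=\frac1{2\pi^2}\sum_{|\zeta_e|=\ell}\frac{\Omega_e}{\zeta_e^{2g-2}}\sum_{k<N}a_{e,k}\,\Gamma(2g-1-k)+O\big(\ell^{-2g}\,\Gamma(2g-1-N)\big),$$
where each shortest saddle connection is counted once. If there is only one, then
$$F_g\sim\Omega_e\,\frac{e^{\pi i(n_e\cdot\Pi n_e+m_e\cdot n_e)}}{2\pi^2}\;\frac{(2g-2)!}{\zeta_e^{2g-2}} .$$

As a check, take $\varphi=(x^2/4-t)dx^2$. Then $\zeta_e=\pm2\pi it$, and Theorem C gives $(2g-1)(2g-3)!/(2\pi^2\zeta_e^{2g-2})$. The exact Harer–Zagier value $B_{2g}t^{2-2g}/(2g(2g-2))$ equals this number times $\sum_{k\ge1}k^{-2g}$.

We do not treat covers of higher degree, curves with logarithmic singularities, or differentials with multiple zeros.

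### 1.4 Method

Eynard's formula glues one Witten–Kontsevich tau function at each zero. We represent that function by a measure supported on the three prongs. This makes $\tau$ a Fredholm determinant of Laplace type (§3), which proves summability. To cross a saddle direction, we identify its two-point kernel with the Green kernel of a rank two flat bundle and compare the bundles on the two sides (§§4–5).

Several ideas come from elsewhere. The fermionic view of $\tau$ follows [17, 18]. Regluing along trajectories is the non-abelianization of Gaiotto, Moore and Neitzke [23]. Airy frames are familiar from Riemann–Hilbert asymptotics. That tau functions change by generating functions of symplectic maps is the viewpoint of [9, 24].

## 2. Truncated Borel sums

Call $f$ *$(\theta,M)$-summable* if $\hat f$ is holomorphic near the segment $[0,Me^{i\theta}]$. In that case put
$$\mathcal S_\theta^Mf=\sum_{n\le0}f_n\hbar^n+\int_0^{Me^{i\theta}}e^{-\zeta/\hbar}\hat f(\zeta)\,d\zeta .$$
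Such series form an algebra that is stable under $\partial_\hbar$ and under substitution into convergent power series. By the usual convolution estimates, $\mathcal S^M_\theta$ respects these operations up to errors $O(\hbar^{-k}e^{-Me^{i\theta}/\hbar})$.

Estimates are for $\hbar\to0$ in closed subsectors of the relevant half-planes. They are locally uniform in holomorphic parameters.

The first lemma is a version of the Ramis–Sibuya argument.

**Lemma 1.** Let $\mathcal U$ be an open set of pairs $(\theta,M)$ that is stable under decreasing $M>0$ and contains all pairs with $M$ small. For $(\theta,M)\in\mathcal U$, let $T_{\theta,M}$ be holomorphic for small $\hbar$ in $|\arg\hbar-\theta|<\pi/2$, with asymptotic power series $f$. Suppose that
$$T_{\theta,M}-T_{\theta',M'}=O\big(|e^{-Me^{i\theta}/\hbar}|+|e^{-M'e^{i\theta'}/\hbar}|\big)\tag{4}$$
when $\theta'=\theta$, and also when $M'=M$ and $\theta'$ is near $\theta$. Then for $L<M$ the series $f$ is $(\theta,L)$-summable, and
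$$T_{\theta,M}-\mathcal S_\theta^Lf=O(e^{-Le^{i\theta}/\hbar}).$$

*Proof.* Take $\theta=0$ and $\delta>0$ small. Define a piecewise holomorphic function $T$ on a small punctured disc. It is $T_{0,M}$ for $|\arg\hbar|<\delta$, and $T_{\pm\delta,M}$ for $\delta<\pm\arg\hbar<(\pi+\delta)/2$. On the rest of the disc it is given by finitely many $T_{\theta',M_0}$ with $M_0$ small.

By (4) and compactness, all jumps of $T$ are exponentially small. Those on the rays $\arg\hbar=\pm\delta$ are $O(e^{-M\cos\delta/|\hbar|})$. All other rays lie in the left half-plane.

Cauchy's formula gives $T(\hbar)=\int d\nu(t)/(t-\hbar)$, where $2\pi i\,d\nu/dt$ is $T$ on the boundary circle and the jump on the rays. Hence
$$f_n=\int t^{-n-1}d\nu(t),\qquad \hat f(\zeta)=\int e^{\zeta/t}t^{-2}d\nu(t).$$
The last integral converges near $[0,L]$ if $L<M\cos\delta$. Integrating it in $\zeta$ gives
$$T-\mathcal S_0^Lf=e^{-L/\hbar}\int\frac{\hbar\,e^{L/t}\,d\nu(t)}{t(t-\hbar)}=O(e^{-L/\hbar})$$
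in closed sectors that avoid the rays. Varying $\delta$ and using (4) gives the estimate for $T_{0,M}$ in every closed subsector. ∎

We write $\mathfrak S_0f=\sum_je^{-\omega_j/\hbar}f^{(j)}$, with $0=\omega_0<\omega_1<\cdots$ and $f^{(0)}=f$, if the following holds for every $L$ and all small $\varepsilon>0$. The series $f^{(j)}$ are $(\theta,L+1)$-summable for $0<|\theta|\le\varepsilon$, and for some $k$
$$\mathcal S_\varepsilon^{L+1}f-\sum_{\omega_j<L}e^{-\omega_j/\hbar}\,\mathcal S_{-\varepsilon}^{L+1}f^{(j)}=O(\hbar^{-k}e^{-L/\hbar})\qquad(\hbar\downarrow0).\tag{5}$$
We define $\mathfrak S_\theta$ by rotation. The next lemma shows that this is the usual Stokes automorphism of resurgence theory.

**Lemma 2.** If (5) holds, then $\hat f$ continues from above across each interval $(\omega_j,\omega_{j+1})\cap(0,L)$. The continuation is $\sum_{i\le j}\hat f^{(i)}(\zeta-\omega_i)$, where each term is the branch from below. Moreover, put
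$$Q_j(\zeta)=\int_0^\infty e^{(\zeta-\omega_j)u}\,(\mathcal S_{-\varepsilon}^{L+1}f^{(j)})(1/u)\,du .$$
If $\omega_1<L$, then $\hat f-Q_1/2\pi i$ is holomorphic at $\omega_1$.

*Proof.* Define $Q_+$ like $Q_0$, with $\varepsilon$ in place of $-\varepsilon$. Put
$$I_+=[0,(L+1)e^{i\varepsilon}],\qquad I_j=\omega_j+[0,(L+1)e^{-i\varepsilon}].$$
Up to a rational function with its only pole at $\omega_j$, the function $Q_j$ is the Cauchy integral $\int_{I_j}\hat f^{(j)}(t-\omega_j)\,dt/(t-\zeta)$. So it continues to $\mathbb C\setminus I_j$. The same holds for $Q_+$ and $I_+$.

By (5), the function $Q_+-\sum Q_j$ extends from $\operatorname{Re}\zeta<0$ to a holomorphic function $H$ on $\operatorname{Re}\zeta<L$. Consider $(H-Q_++\sum Q_j)/2\pi i$ on this half-plane with the segments removed. It vanishes outside the wedge between $I_+$ and $I_0$.

By Plemelj's formula it equals $\hat f$ on the inner sides of $I_+$ and $I_0$, and it jumps by $\hat f^{(j)}(\zeta-\omega_j)$ across $I_j$. It is therefore the continuation of $\hat f$ to the slit wedge, and both claims follow. ∎

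## 3. The partition function as a Fredholm determinant

### 3.1 The Airy measure

Near each zero $a$, choose a coordinate $z$ on $\Sigma$ with $\lambda=-z^2dz$ and $\sigma z=-z$. Then $x=z^2$ is a coordinate on $X$, and the distance to $a$ is $\frac23|z|^3$.

Let $k_\nu(s)=(2s/\pi)^{1/2}e^sK_\nu(s)$, where $K_\nu$ is the modified Bessel function. For $|\arg\hbar-\theta|<\pi/2$ put
$$u_1(z)=k_{1/3}(z^3/3\hbar),\qquad u_2(z)=z\,k_{2/3}(z^3/3\hbar),$$
with cuts along the three rays $z^3\in-e^{i\theta}\mathbb R_+$. All rays are oriented outwards. We use the following standard facts.

- The functions $z^{-1/2}e^{-z^3/3\hbar}u_i$ are constant multiples of $\mathrm{Ai}$ and $\mathrm{Ai}'$, evaluated at a multiple of $\hbar^{-2/3}x$.
- We have $u_i=O(z^{1/2})$ at $0$. At infinity, $u_1\to1$ and $u_2/z\to1$.
- The $u_i$ are the Borel sums of their $\hbar$-expansions. The Borel transforms continue radially except through $\zeta=-\frac23z^3$.
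- The Wronskian is $u_2(z)u_1(-z)-u_1(z)u_2(-z)=2z$.

On the cuts, the connection formula for $K_\nu$ gives
$$u_i(z)_{\rm left}-u_i(z)_{\rm right}=-i\,e^{2z^3/3\hbar}\,u_i(-z).\tag{6}$$

Define the Airy kernel
$$K(p,q)=\frac{u_2(p)u_1(-q)-u_1(p)u_2(-q)}{p^2-q^2}.$$
Let $\Upsilon=\{z:\frac23z^3\in[0,Me^{i\theta}]\}$, where $0<M\le\infty$. Define a complex measure $\mu=\mu_{\theta,M}$ by
$$\int f\,d\mu=\frac1{2\pi}\int_\Upsilon e^{-2z^3/3\hbar}f(z,-z)\,dz-\frac1{4\pi^2}\int_\Upsilon\!\int_\Upsilon e^{-2(z^3+w^3)/3\hbar}K(w,-z)f(z,-w)\,dz\,dw .$$

The bounds on $u_i$, together with the maximum principle near $w=z$, give
$$|K(w,-z)|\le C_0/(|z|+|w|)\qquad(z,w\in\Upsilon).$$
By scaling, the constant $C_0$ is uniform on the whole half-plane of $\hbar$. Hence, in closed subsectors,
$$\int(|z|+|w|)^k\,d|\mu|=O(|\hbar|^{(k+1)/3}).\tag{7}$$

For $M=\infty$, equation (6) and Cauchy's formula in each variable give
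$$K(p,q)-\frac1{p-q}=-\frac1{2\pi}\int_\Upsilon\frac{e^{-2w^3/3\hbar}K(w,q)}{p+w}\,dw=\frac1{2\pi}\int_\Upsilon\frac{e^{-2z^3/3\hbar}K(p,-z)}{q-z}\,dz .$$
Substituting the second expression into the first gives
$$K(p,q)=\frac1{p-q}+\int\frac{d\mu(z,w)}{(p-w)(q-z)}.\tag{8}$$
So the moments of $\mu_{\theta,\infty}$ are the coefficients of the asymptotic expansion of $K$. In formal identities, $\mu$ denotes the $\mathbb C[[\hbar]]$-valued functional on $\mathbb C[[z,w]]$ with these moments.

### 3.2 The formal identity

For a collection $\xi=(\xi_a)$ of holomorphic germs at the zeros, put $\langle\omega,\xi\rangle=\sum_a\operatorname{Res}_a\xi_a\omega$ and
$$Z[\xi]=\exp\sum_{2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\langle\omega_{g,n},\xi^{\otimes n}\rangle .$$
The stable $\omega_{g,n}$ have no residues and no $A$-periods. The bilinear relations therefore give
$$\mathcal Z(\nu)=e^{\pi i\nu\cdot\Pi\nu}\,Z\big[2\pi i\textstyle\int_a\nu\cdot v\big].$$

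Let $Z_{\rm Ai}$ be the functional $Z$ of the Airy curve $(\mathbb P^1,-z^2dz)$. This is the Witten–Kontsevich tau function. We use two known results.

**Eynard's formula** ([1, Theorem 4.1]; see also [3]). Choose the Airy curve as the local model at every zero. The sum over coloured stable graphs is then Wick's formula for
$$Z[\xi]=\mathbb E\prod_aZ_{\rm Ai}[\xi_a+\Xi_a].\tag{9}$$
Here $\Xi$ is the formal centred Gaussian field with covariance
$$\mathbb E\,\Xi_a(z)\Xi_{a'}(w)=\int_0^z\!\!\int_0^w\Big(\omega_{0,2}-\delta_{aa'}\frac{dz\,dw}{(z-w)^2}\Big).$$

**Kontsevich's theorem in affine coordinates** [19]. The functional $Z_{\rm Ai}$ is a KP tau function whose affine coordinates are generated by $K(p,q)-(p-q)^{-1}$. By (8) and Giambelli's formula, its Schur expansion reads
$$Z_{\rm Ai}[\xi]=\operatorname{Det}_\mu\frac{e^{\xi(z)-\xi(w)}-1}{z-w},\qquad \operatorname{Det}_\mu R:=\sum_{k\ge0}\frac1{k!}\int\det[R(z_i,w_j)]_{i,j=1}^k\prod_{i=1}^kd\mu(z_i,w_i).\tag{10}$$
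To check the normalization, the moments of $z^2,zw,w^2$ are $\frac{5\hbar}{24},-\frac{7\hbar}{24},\frac{5\hbar}{24}$. For $\xi=\sum t_kz^k$ they give the correct first term $\hbar(t_1^3/6+t_3/8)$.

Identify $(\alpha,\beta)$ with the class $c\in H^1(\Sigma,\mathbb C)$ such that $c(A_j)=2\pi i\alpha_j$ and $c(B_j)=-2\pi i\beta_j$. Put
$$\vartheta_c(u)=\sum_{\nu\in\alpha+\mathbb Z^r}e^{\pi i\nu\cdot\Pi\nu+2\pi i\nu\cdot(u+\beta)},$$
and assume for now that $\vartheta_c(0)\ne0$.

Let $\mathcal L_c=K_\Sigma^{1/2}\otimes\chi_c$. Here $K_\Sigma^{1/2}$ is the spin structure of characteristic zero, and $\chi_c$ is the flat bundle whose sections are functions with multipliers $e^{c(\gamma)}$. With the prime form $E(p,q)\sim p-q$, the Szegő kernel of $\mathcal L_c$ is
$$S(p,q)=\frac{\vartheta_c(\int_q^pv)}{\vartheta_c(0)E(p,q)}.$$

Choose disjoint $\sigma$-invariant topological discs $D_a\ni a$ on which $z$ is a coordinate. Trivialize $\mathcal L_c$ on $D_a$ by $\sqrt{dz}$ and a flat frame. Let $C(p,q)=1/(p-q)$ if $p$ and $q$ lie in the same $D_a$, and let $C(p,q)=0$ otherwise. Then $R=S-C$ is holomorphic on each $D_a\times D_{a'}$. From now on, $\mu$ is the sum of one Airy measure on each $D_a\times D_a$.

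**Proposition 3.** As formal series,
$$\tau[\xi]:=\sum_{\nu\in\alpha+\mathbb Z^r}e^{\pi i\nu\cdot\Pi\nu+2\pi i\nu\cdot\beta}Z\big[\xi+2\pi i\textstyle\int_a\nu\cdot v\big]=\vartheta_c(0)\operatorname{Det}_\mu\big(e^{\xi(z)-\xi(w)}S-C\big).$$
In particular, $\tau=\vartheta_c(0)\operatorname{Det}_\mu R$.

*Proof.* Let $\Xi'=\Xi+2\pi i\int_a\nu\cdot v$. Let $\mathbb E'$ average over $\Xi$ and over $\nu$, using the displayed weights divided by $\vartheta_c(0)$. By (9) and (10),
$$\tau[\xi]=\vartheta_c(0)\,\mathbb E'\operatorname{Det}_\mu\big(e^{(\xi+\Xi')(z)-(\xi+\Xi')(w)}C-C\big).$$

Expand each determinant of a difference as a signed sum of products of complementary minors. A minor of $C$ vanishes unless it contains equally many $z$'s and $w$'s from each disc. Since $z_i$ and $w_i$ lie in the same disc, the complementary minor then has this property too.

For such a minor, label the points so that $z_i$ and $w_i$ again lie in the same disc. Fay's identity [20, Corollary 2.19] is
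$$\det S(z_i,w_j)=\frac{\vartheta_c(\sum_i\int_{w_i}^{z_i}v)}{\vartheta_c(0)}\cdot\frac{\prod_{i<j}E(z_i,z_j)E(w_j,w_i)}{\prod_{i,j}E(z_i,w_j)}.$$
We have $d_zd_w\log E=\omega_{0,2}$. So by Cauchy's determinant formula, the second factor equals
$$\det C(z_i,w_j)\cdot\mathbb E\,e^{\sum_i(\Xi(z_i)-\Xi(w_i))}.$$
The first factor is the average over $\nu$. Hence
$$\mathbb E'\det\big[e^{\Xi'(z_i)-\Xi'(w_j)}C(z_i,w_j)\big]=\det S(z_i,w_j).$$
Reassembling the minors proves the claim. ∎

### 3.3 Convergence

The *legs* of direction $\theta$ and length $M$ are the initial segments of the prongs. Let $\mathcal U$ be the set of $(\theta,M)$ such that no saddle connection of direction $\theta$ has length at most $2M$. This set has the properties required in Lemma 1.

For $(\theta,M)\in\mathcal U$, the legs form disjoint embedded tripods. The coordinate $z$ continues along them, so we may take each $D_a$ to contain the preimage $\Upsilon\cup(-\Upsilon)$ of its tripod. Define
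$$T_{\theta,M}=\vartheta_c(0)\operatorname{Det}_{\mu_{\theta,M}}R.\tag{11}$$

**Proposition 4.** For $(\theta,M)\in\mathcal U$ and $L<M$, the series $\tau$ is $(\theta,L)$-summable, and $T_{\theta,M}-\mathcal S^L_\theta\tau=O(e^{-Le^{i\theta}/\hbar})$.

*Proof.* By Hadamard's inequality, the $k$-th term of the Fredholm series is at most $k^{k/2}(\|R\|_\infty\|\mu\|)^k/k!$, where $\|\mu\|$ is the total variation. So the series converges, and it is Lipschitz in $\mu$ on bounded sets. Taylor's formula, (7) and Proposition 3 show that $T_{\theta,M}$ has asymptotic expansion $\tau$.

Changing $M$ changes $\mu$ by a measure whose total variation is bounded by the right side of (4). The determinants are holomorphic in all their variables. So by Cauchy's theorem, a small change of $\theta$ amounts to adding arcs of the circle $\frac23|z|^3=M$ to $\Upsilon$. This also changes $\mu$ by such a measure. Thus (4) holds, and Lemma 1 applies. ∎

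**Removing the condition $\vartheta_c(0)\neq0$.** Let $\mathcal M$ be the span of the series $\hbar^{-j}\int\tau(c)\,d\nu(c)$, where $j\ge0$ and $\nu$ is a compactly supported measure on $\mathbb C^{2r}$. This space contains all values of the $c$-derivatives of $\tau$. It also contains
$$\mathcal Z(\alpha)=\int_{[0,1]^r}e^{-2\pi i\alpha\cdot\beta}\tau\,d\beta.$$

Every point of $\mathbb C^{2r}$ is the centre of a circle, in some complex line, that misses the divisor $\vartheta_c(0)=0$. By the mean value property and a partition of unity, we can move the support of $\nu$ off this divisor without changing its action on entire functions. So our locally uniform statements off the divisor pass to all of $\mathcal M$ by integration.

### 3.4 Proof of Theorem A(2)

Under the hypotheses, the prongs cut $X$ into finitely many half-planes and strips, with one zero on each boundary line [22, §3]. Each strip is crossed by one saddle connection. Choose the sign of its period $\zeta_j$ so that $\operatorname{Im}(e^{-i\theta}\zeta_j)>0$.

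Any saddle connection crosses a sequence of strips, so its period is, up to sign, a nonempty sum of the $\zeta_j$. Hence there are $\rho>0$ and a closed interval $I$ around $\theta$ such that
$$|\operatorname{Im}(e^{-i\theta'}\zeta_e)|\ge8\rho\qquad\text{for all }e\text{ and all }\theta'\in I.$$
So each $\theta'\in I$ has no saddle connections, and its strips have height at least $8\rho$. We take $D_a$ to be the preimage of the $4\rho$-neighbourhood of the infinite tripod.

We claim that, on these tripods and uniformly in $\theta'\in I$,
$$|R(z,w)|\le C_0e^{C_0(|z|^3+|w|^3)}.$$
In smooth metrics on $\Sigma$ and $\mathcal L_c$ we have $|S(p,q)|\le C_0/\operatorname{dist}(p,q)$. Near a pole of $\lambda$, the logarithm of the ratio of the smooth and flat metrics is Lipschitz for the flat metric. Flat frames of $\chi_c$ and its dual grow at most exponentially with length. This proves the bound for points at flat distance at least $\rho$. The maximum principle gives it for closer points.

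Absorb the exponential factors into $\mu$. Hadamard's inequality shows that $T_{\theta',\infty}$ is holomorphic and bounded on $\operatorname{Re}(e^{i\theta'}/\hbar)\ge u_0$ for some $u_0$, uniformly in $\theta'\in I$. By Laplace inversion, $\hbar^2T_{\theta',\infty}$ is the Laplace transform of a continuous function on $e^{i\theta'}\mathbb R_+$ that is bounded by $C_0e^{u_0|\zeta|}$.

On $\arg\hbar=\theta'$ we have $T_{\theta',\infty}-T_{\theta',M}=O(e^{-M/|\hbar|})$ for every $M$. A function whose Laplace transform is $O(e^{-L/|\hbar|})$ vanishes up to length $L$. So by Proposition 4, our continuous function is the Borel transform of $\hbar^2\tau$.

That transform thus has exponential growth in the sector $I$, and so does $\hat\tau$ by Cauchy's estimates. Hence $\tau$ is Borel summable, and **its Borel sum is the Fredholm determinant $T_{\theta,\infty}$**. Summability follows for all of $\mathcal M$, and for $F=\log\mathcal Z(0)$. ∎

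## 4. The two-point kernel

For kernels $P$ and $Q$ write $(P\mu Q)(p,q)=\int P(p,w)Q(z,q)\,d\mu(z,w)$. Put
$$\tilde\mu=\mu-\mu R\mu+\mu R\mu R\mu-\cdots,\qquad G=S-S\tilde\mu S.$$
Define a 1-form $J$ as the constant term of $G(p,q)$ at $p=q$, in a flat frame of $\chi_c$:
$$J(p)=\sum_j\partial_{u_j}\log\vartheta_c(0)\,v_j(p)-\int S(p,w)S(z,p)\,d\tilde\mu(z,w).$$

These definitions make sense formally. They also make sense with $\mu=\mu_{\theta,M}$, for small $\hbar$ and for $p,q$ not above the legs. The proof of Proposition 4 applies, with a geometric series in place of Hadamard's inequality. So the formal $G$ and $J$ are summable there, locally uniformly, and their truncated sums agree with the analytic versions up to the same error.

**Lemma 5.** Near the zeros, write the formal kernel $G$ as a matrix. Use the frame $(u_1(p),u_2(p))$ over functions of $x=p^2$, and the dual frame $(-u_2(-q),u_1(-q))$ over functions of $x'=q^2$. Then its coefficients are holomorphic at the zeros, apart from the diagonal pole $\mathbf 1/(x-x')$.

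*Proof.* Put $\tilde R=R-R\mu R+\cdots$. By (8) we have $K=C-C\mu C$, where $K$ is extended by zero in the same way as $C$. Expanding $S=C+R$ gives
$$G=K+(1-C\mu)\tilde R(1-\mu C).$$
In the stated frames, $K=\mathbf 1/(x-x')$. For a holomorphic germ $f$, equation (8) gives, order by order in $\hbar$,
$$((1-C\mu)f)(p)=-\frac1{2\pi i}\oint_{|q|=\rho>|p|}K(p,q)f(q)\,dq .$$
By the definition of $K$, this is a combination of $u_1(p)$ and $u_2(p)$ with coefficients holomorphic in $p^2$. The same argument applies in $q$. ∎

**Lemma 6.** Formally,
$$\partial_\hbar\log\tau=-\hbar^{-2}\sum_a\operatorname*{Res}_a\Phi_aJ-\frac b{24\hbar}.\tag{12}$$
If a variation $\delta c$ is represented by a smooth closed 1-form $\eta$ that vanishes on the $D_a$, then
$$\delta\log T_{\theta,M}=\frac1{2\pi i}\int_\Sigma\eta\wedge J+2\pi i\,\beta\cdot\delta\alpha.\tag{13}$$

*Proof.* The trace expansion of the logarithm gives $\delta\log\operatorname{Det}_\mu R=\int\delta R\,d\tilde\mu$. By Proposition 3, the derivative of $\log\tau[t\xi]$ at $t=0$ is therefore
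$$\int(\xi(z)-\xi(w))S(z,w)\,d\tilde\mu=\langle J,\xi\rangle .$$
The equality follows by taking residues at $p=w$ and $p=z$.

The dilaton equation says that the derivative of $Z_{\rm Ai}$ in the direction $\Phi=-z^3/3$ is $-(\hbar^2\partial_\hbar+\hbar/24)Z_{\rm Ai}$. The average $\mathbb E'$ does not depend on $\hbar$, so (12) follows from (9).

The variation $\delta c$ changes $\bar\partial$ to $\bar\partial+\eta^{0,1}$. The Cauchy–Pompeiu formula gives
$$\delta S(z,w)=-\frac1{2\pi i}\int_\Sigma\eta(p)\wedge S(z,p)S(p,w).$$
Integrating against $\tilde\mu$ gives the contribution to (13) of the second term of $J$.

At $u=0$ we have $\partial_{\beta}\vartheta_c=\partial_{u}\vartheta_c$ and $\partial_{\alpha}\vartheta_c=\Pi\,\partial_{u}\vartheta_c+2\pi i\beta\,\vartheta_c$. The bilinear relations give $\int\eta\wedge v=2\pi i(\Pi\,\delta\alpha+\delta\beta)$. These identities give the remaining terms of (13). ∎

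## 5. Crossing a saddle direction

We now prove (2). Rotating $\lambda$ and $\hbar$ together, we may take $\theta=0$. Fix $L$, and fix $c$ with $\vartheta_c(0)\neq0$.

Take $\varepsilon$ so small that $(L+1)\cos\varepsilon>L$ and $(\theta,L+2)\in\mathcal U$ for $0<|\theta|\le\varepsilon$. We use legs of direction $\pm\varepsilon$ and length $L+2$. Write $\tau^\pm,G^\pm,J^\pm$ for the truncated sums $\mathcal S^{L+1}_{\pm\varepsilon}$.

### 5.1 Two flat bundles

Consider functions that are holomorphic for $x$ in an open set and $\hbar$ in a small sector around $\mathbb R_+$. Call such a function $f$ *moderate* if $f=O(\hbar^{-k})$ for some $k$. Call it *negligible* if $e^{L/\hbar}f$ is moderate.

Let $\mathcal O_L$ be the sheaf, on $X$ or $X\times X$, of germs of moderate functions modulo negligible ones. In forming germs, the sector may shrink. We write $\equiv$ for equality modulo negligible terms. All the errors of truncated summation are negligible.

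There is a smooth analogue of $\mathcal O_L$, with bounds on all derivatives. By Cauchy's estimates, $\partial_\hbar$ acts on both sheaves. Using a finite partition of unity, integration, Stokes' theorem and the residue theorem all hold modulo negligible terms.

Choose $K_X^{1/2}$ and put $V=\pi_*\mathcal L_c\otimes K_X^{-1/2}$. Away from the zeros and poles, $K_\Sigma^{1/2}\otimes\pi^*K_X^{-1/2}$ has trivial square, so $V$ has a diagonal flat connection there. Adding $\lambda/\hbar$ to it defines $\nabla$.

Represent a section over $D_a$ by a function $f(z)$. A prong $h$ corresponds to a ray on which $z^3>0$. Near this ray, the coordinates of $f$ in a $\nabla$-flat frame are
$$\Psi_h=z^{-1/2}\big(ie^{z^3/3\hbar}f(-z),\ e^{-z^3/3\hbar}f(z)\big)^T .$$
Let $N_h$ be the flat endomorphism with matrix $E_{12}$ in these coordinates. Explicitly, for $z$ near the ray,
$$(N_hf)(-z)=-ie^{-2z^3/3\hbar}f(z),\qquad (N_hf)(z)=0.$$

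Continuing through the sector from $h$ to $h^+$ gives $\Psi_{h^+}=\pm W\Psi_h$, where $W=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Hence
$$N_{h^+}=N_{h^-}=-E_{21}\quad\text{in the coordinates }\Psi_h.\tag{14}$$

Define $\mathcal E^\pm(c)$ by regluing $V\otimes\mathcal O_L$ along each leg $h$ of direction $\pm\varepsilon$:
$$f_{\rm left}=(1+N_h)f_{\rm right}.$$
The endomorphism $N_h$ is moderate along the leg and negligible near its far end, so this is well defined away from the zeros.

By (6), the pair $(u_1,u_2)$ is a frame of the reglued bundle on $\pi(D_a)\setminus\{a\}$. We use this *Airy frame* to extend the bundle over $a$. Its flat coordinates are entire in $x$ and have constant determinant, so $\nabla$ extends holomorphically as well.

**Lemma 7.** The kernel $G^\pm$ extends to a section of $(\mathcal E^\pm\otimes K_X^{1/2})\boxtimes((\mathcal E^{\pm})^*\otimes K_X^{1/2})$ whose only singularity is the diagonal pole $\mathbf 1/(x-x')$. There is only one such section.

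*Proof.* Off the legs, the formal $G$ and the formal $u_i$ are summable. So $G$, written in the Airy frames, is summable along a contour surrounding each tripod. By Lemma 5, its coefficients are holomorphic inside the contour once the diagonal pole is subtracted. By Cauchy's formula it is summable inside as well. Truncated summation respects products modulo negligible terms, so these local sums glue to $G^\pm$.

If $H$ is the difference of two such sections, apply the residue theorem in $y$ to $G^\pm(x,y)H(y,x')$. It gives $H(x,x')\equiv0$. ∎

### 5.2 The holonomy of a saddle connection

**Lemma 8.** If $h$ and $\bar h$ are the two ends of $e$, then $N_{\bar h}=-Y_hE_{21}$ in the coordinates $\Psi_h$.

*Proof.* The maps $N_h$ and $N_{\bar h}$ go between the two sheets in opposite directions. So it suffices to show that $\operatorname{tr}N_hN_{\bar h}=\Omega_ex_e$.

Apart from a spin factor, this trace is the parallel transport around $-\gamma_e$, which is $e^{c(\gamma_e)-\zeta_e/\hbar}$. The spin factor is the composite of two lifts of $\sigma$ to $K_\Sigma^{1/2}$. Each lift acts as $-i$ on the fibre at one end of $e$, and has square $-1$.

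Pull back to an immersed annulus around $\gamma_e$, with a coordinate $t$ such that $\sigma t=1/t$. The ends of $e$ are $t=\pm1$. There are two cases.

- If $\sqrt{dt}$ is single valued, a lift multiplies it by $\pm i/t$. Our two lifts are then opposite, and their composite is $+1$.
- Otherwise $\sqrt{dt/t}$ is single valued. The two lifts then agree, and their composite is $-1$.

By Johnson's theorem [21], the first case occurs exactly when $q(\gamma_e)$ plus the number of double points of $\gamma_e$ is even. Here $q$ is the quadratic form of the spin structure. For characteristic zero it is $q(m\cdot A+n\cdot B)=m\cdot n \bmod 2$. The curve $\gamma_e$ has one double point if $e$ is a loop, and none otherwise. So the spin factor is $\Omega_e(-1)^{m_e\cdot n_e}$. ∎

### 5.3 Comparing the bundles

Let $c'$ correspond to $(\alpha',\beta')$. Equivalently, for every cycle $\gamma$,
$$c'(\gamma)=c(\gamma)+\sum_e(\gamma_e\cdot\gamma)\log d_e.$$
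We realize $\mathcal L_{c'}$ by regluing $\mathcal L_c$ along each $\gamma_e$, with $f_{\rm left}=d_e^{-1}f_{\rm right}$.

**Proposition 9.** There is a flat isomorphism $\mathcal E^+(c)\cong\mathcal E^-(c')$ over $\mathcal O_L$ that is the identity near the poles of $\varphi$.

*Proof.* **Step 1: moving the legs onto the horizontal graph.** Let $\Gamma$ be the union of the saddle connections of direction $0$ and the initial segments, of length $L+3$, of the other prongs of direction $0$.

The angle between adjacent prongs is $\pi$. So the sides of $\Gamma$ have disjoint collars that are flat rectangles or cylinders. For small $\varepsilon$, all legs lie in these collars. A leg of direction $+\varepsilon$ runs on the left of its prong, and a leg of direction $-\varepsilon$ runs on the right.

Fix the sign. Within one collar the legs are parallel and run the same way, so any product of their endomorphisms vanishes. At a point of the collar, apply the gauge transformation $1\pm\sum N$. The sum is over the crossings of legs with the vertical segment from that point to the outer boundary of the collar.

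This transformation is flat and moderate. Its discontinuities below the far ends of the legs are negligible. It removes the jumps on the legs and puts them on $\Gamma$.

Write $s_hN_h$ for the sum of the endomorphisms that run along $h$. It consists of $N_h$ and of those that arrive along the neighbouring prong $h^\pm$ and pass the zero. By (14) and Lemma 8,
$$s_h=1+y_{h^\pm},\qquad y_h=Y_hs_{\bar h}.\tag{15}$$
The actual sums stop where the legs end. The omitted terms of the convergent solution of (15) are negligible, so we use the exact solution from now on.

Put $U(s)=1+sE_{12}$. In the coordinates $\Psi_h$, the jump from the right of $h$ to its left is now
$$U(s_h)\,U(y_h)^T\ \text{ for }\mathcal E^+,\qquad U(y_h)^T\,U(s_h)\ \text{ for }\mathcal E^-.\tag{16}$$

**Step 2: the condition at a zero.** Consider jumps of either form (16), with arbitrary constants $s_h$ and $y_h$. We have $WU(y)^TW^{-1}=U(-y)$. So the monodromy around a zero is conjugate, up to a fixed sign, to the product of the three matrices $WU(t_h)$, where $t_h=s_h-y_{h^\pm}$.

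When all $t_h=1$ this product is $-\mathbf 1$, and the monodromy is trivial because the Airy frame exists. Conversely,
$$WU(t_2)WU(t_1)=\begin{pmatrix}-1&-t_1\\t_2&t_1t_2-1\end{pmatrix},\qquad-(WU(t_3))^{-1}=\begin{pmatrix}-t_3&-1\\1&0\end{pmatrix},$$
and these agree only when $t_1=t_2=t_3=1$. So the monodromy around the zeros is trivial if and only if $s_h=1+y_{h^\pm}$ for all $h$.

**Step 3: refactoring.** Start with $\mathcal E^+(c)$, for which (15) is the system (1). With $d=1+sy$ we have
$$U(s)\,U(y)^T=U(y/d)^T\begin{pmatrix}d&0\\0&d^{-1}\end{pmatrix}U(s/d).$$
The curve $\gamma_e$ runs along $h$ on the sheet of the second coordinate, and returns on the other sheet. So the diagonal factors are exactly the regluing that turns $\mathcal L_c$ into $\mathcal L_{c'}$.

In flat coordinates for $\mathcal L_{c'}$, the remaining jumps have the form $U(y'_h)^TU(s'_h)$. Read such a jump from the other end of the saddle connection, and use Lemma 8 for $c'$. This gives $y'_h=Y_h(c')s'_{\bar h}$.

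The monodromy around each zero is still trivial, so Step 2 gives $s'_h=1+y'_{h^-}$. For small $\hbar$ this linear system has a unique solution. Hence these are exactly the jumps (16) of $\mathcal E^-(c')$. Undoing Step 1 for that bundle gives the required isomorphism away from the zeros.

**Step 4: extension over the zeros.** All of $y_h$, $y'_h$ and $d_e-1$ are $O(e^{-\delta/|\hbar|})$ for some $\delta>0$. So on a small punctured disc around a zero, the isomorphism is given in flat coordinates by a constant matrix $\mathbf 1+O(e^{-\delta/|\hbar|})$.

Conjugating to the Airy frames gives a matrix that is holomorphic in $x$. The conjugation multiplies the error by at most $|\hbar|^{-k}e^{C_0|x|^{3/2}/|\hbar|}$. So this matrix and its inverse are moderate on a smaller disc. ∎

### 5.4 Comparing the partition functions

In a local frame of $\mathcal E^\pm$, write $\nabla=d+\mathcal A$ and
$$G^\pm=\Big(\frac{\mathbf 1}{x-x'}+G_0(x)+O(x-x')\Big)\sqrt{dx}\sqrt{dx'}.$$
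Under a change of frame, the inhomogeneous terms of $G_0\,dx$ and $\mathcal A$ cancel. So
$$\mathcal J=G_0\,dx+\mathcal A$$
is a holomorphic 1-form with values in $\operatorname{End}\mathcal E^\pm$, defined away from the poles. Off the legs, its diagonal entries are the two values of $J^\pm+\lambda/\hbar$. By the uniqueness in Lemma 7, Proposition 9 identifies the forms $\mathcal J$ of $\mathcal E^+(c)$ and $\mathcal E^-(c')$.

Next we lift $\partial_\hbar$ to each bundle. For $\mathcal E^+(c)$ put $\eta=0$. For $\mathcal E^-(c')$, identify $\mathcal L_{c'}$ smoothly with $\mathcal L_c$, with the connection shifted by
$$\eta=\sum_e(\log d_e)\,\kappa_e.$$
Here $\kappa_e$ is a closed form dual to $\gamma_e$ in $H^1_c(\Sigma\setminus\text{poles})$, chosen to vanish on the discs $D_a$. With our orientations,
$$\oint_\gamma\kappa_e=\gamma_e\cdot\gamma,\qquad\int_\Sigma\kappa_e\wedge\lambda=-\oint_{\gamma_e}\lambda=\zeta_e.$$
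The identification can be taken to be the identity near the poles.

Choose $\sigma$-invariant cutoff functions $\rho_a$, supported in $D_a$ and equal to $1$ near the tripod. Put
$$\mathsf D=\partial_\hbar-\hbar^{-2}\sum_a\rho_a\Phi_a .$$
Near a tripod, $\mathsf D$ is differentiation of the flat coordinates $\Psi_h$. So it preserves the jump conditions. By the Airy equation, it acts on the Airy frame by a matrix that is polynomial in $x$ and $\hbar^{-1}$. Hence $\mathsf D$ acts on smooth sections of $\mathcal E^\pm$.

The commutator $[\mathsf D,\nabla]$ is diagonal. It is given by the following 1-form on $\Sigma$:
$$\varpi=\partial_\hbar\eta-\hbar^{-2}\Big(\lambda-\sum_ad(\rho_a\Phi_a)\Big).$$
This form vanishes near the tripods and has type $(1,0)$ near the poles. So the integrand in
$$\mathcal I^\pm:=\int_X\operatorname{tr}\big([\mathsf D,\nabla]\wedge\mathcal J\big)\equiv\int_\Sigma\varpi\wedge J^\pm+\frac1\hbar\int_\Sigma\partial_\hbar\eta\wedge\lambda$$
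vanishes near the poles.

Under Proposition 9, the two operators $\mathsf D$ differ by a smooth endomorphism $u$ that vanishes near the poles. The two integrands therefore differ by $\operatorname{tr}(\nabla u\wedge\mathcal J)=d\operatorname{tr}(u\mathcal J)$, up to sign. By Stokes' theorem,
$$\mathcal I^+\equiv\mathcal I^-.$$

Now apply truncated summation to (12), writing each residue as an integral around the tripod. By Stokes' theorem, that integral is $-\frac1{2\pi i}\int d(\rho_a\Phi_a)\wedge J^\pm$. Together with (13), this gives
$$\frac d{d\hbar}\log\tau^+(c)\equiv\frac{\mathcal I^+}{2\pi i}-\frac b{24\hbar},$$
$$\frac d{d\hbar}\log\tau^-(c')\equiv\frac{\mathcal I^-}{2\pi i}-\frac b{24\hbar}-\frac1{2\pi i}\sum_e\frac{\zeta_e}\hbar\,\partial_\hbar\log d_e+2\pi i\,\beta'\cdot\partial_\hbar\alpha' .$$
Both partition functions tend to $\vartheta_c(0)$ as $\hbar\to0$. Subtracting and integrating gives
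$$\tau^+(c)\equiv e^{\mathcal W}\tau^-(c').$$

Expanding in the $x_e$ gives (5), with
$$\mathfrak S_0=1+\sum_\omega e^{-\omega/\hbar}\,\mathfrak D_\omega .\tag{17}$$
Here $\omega$ runs over the nonempty sums of the periods $\zeta_e>0$. Each $\mathfrak D_\omega$ is a differential operator in $c$ that does not depend on $L$. Its coefficients are entire in $c$ and polynomial in $\hbar^{-1}$.

By §3.3, the relation holds for every $c$ and passes to every $f\in\mathcal M$, with all $f^{(j)}\in\mathcal M$. This proves (2). ∎

## 6. Completion of the proofs

### Formula (3)

Suppose the saddle connections are pairwise disjoint.

- If $e$ has distinct ends, then $s_h=s_{\bar h}=1$, so $d_e=1-x_e$.
- If $e$ is a loop, label its ends so that $\bar h=h^+$. Then $s_{\bar h}=1$ and $s_h=1+x_es_h$, so $d_e=(1-x_e)^{-1}$.

In both cases $d_e=(1-x_e)^{\Omega_e}$.

Put $t_e=(\log d_e)/2\pi i$, $\mathbf m=\sum t_em_e$ and $\mathbf n=\sum t_en_e$. Disjointness gives $m_e\cdot n_{e'}=m_{e'}\cdot n_e$, so
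$$\mathcal W=\sum_e\Big(\frac{\zeta_et_e}\hbar-\frac{\Omega_e}{2\pi i}\operatorname{Li}_2(x_e)\Big)+2\pi i\,\mathbf n\cdot\beta-\pi i\,\mathbf m\cdot\mathbf n.$$

Under the transform $\mathcal Z\mapsto\tau$, the operator $P_e$ becomes
$$n_e\cdot\partial_\alpha+m_e\cdot\partial_\beta-2\pi i\,n_e\cdot\beta.$$
These operators commute with one another and with all the $x_{e'}$. Therefore
$$e^{-\sum t_eP_e}\tau=e^{2\pi i\,\mathbf n\cdot\beta-\pi i\,\mathbf m\cdot\mathbf n}\,\tau(\alpha',\beta').$$
By the quasi-periodicity of $\tau$, the operator $e^{-\Lambda_e}$ acts as multiplication by $x_e$. So (2) reads
$$\mathfrak S_\theta\tau=\exp\Big(\sum_e\Big[t_e\Lambda_e-\frac{\Omega_e}{2\pi i}\operatorname{Li}_2(e^{-\Lambda_e})\Big]\Big)\tau.$$
Taking a Fourier coefficient in $\beta$ gives (3). This completes Theorem B. ∎

### Theorem A(1) and A(3)

Part (1) for $f\in\mathcal M$ follows from Proposition 4, (17) and Lemma 2. It follows for $F$ by taking the logarithm.

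For part (3), let $f\in\mathcal M$. Finitely many rays contain a period $\zeta_e$ with $|\zeta_e|\le L$. They cut the disc $|\zeta|<L$ into sectors on which $\hat f$ is holomorphic.

The inverse of (17) has the same form as (17). So by Lemma 2 and its mirror image, $\hat f$ continues from each sector across its bounding rays, except at sums $\omega$ of periods lying on those rays. Call the germs obtained on these closed sectors *radial branches*.

At a point $\zeta_1$ of a bounding ray, the two radial branches differ by a finite sum of radial branches of functions $\hat f_\omega(\zeta-\omega)$. Here $f_\omega\in\mathcal M$, and $\omega$ is such a sum lying strictly between $0$ and $\zeta_1$.

We claim that a radial branch at $\zeta_0$ continues along every polygonal path from $\zeta_0$ that avoids $\mathcal P(L)$ and satisfies $|\zeta_0|+\text{length}<L$. We use induction on $\lfloor L/\ell\rfloor$, where $\ell$ is the minimal length of a saddle connection. The case $L<\ell$ is part (1), as is the case of no saddle connections.

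Split the path into finitely many pieces, each in one closed sector. At each junction $\zeta_1$, switch to the radial branch of the next sector. This creates finitely many terms $\hat f_\omega(\zeta-\omega)$. For each of them,
$$|\omega|\ge\ell,\qquad|\zeta_1-\omega|=|\zeta_1|-|\omega|,\qquad\omega+\mathcal P(L-|\omega|)\subset\mathcal P(L).$$
So the induction hypothesis, with $L-|\omega|$ in place of $L$, continues each new term along the rest of the path. This proves the claim.

The claim bounds the radii of convergence from below along nearby polygonal paths. So it extends to rectifiable paths by approximation.

Finally, substituting a resurgent series without constant term into a convergent power series gives a resurgent series [25, Theorem 1.3]. Hence $F=\log\mathcal Z(0)$ is resurgent. ∎

### Theorem C

For any configuration of saddle connections, $\log d_e=-\Omega_ex_e$ up to terms of degree at least two in the $x$'s. To first order, the computation that gave (3) therefore applies without disjointness:
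$$\mathfrak S_\theta\mathcal Z=\mathcal Z-\sum_e\frac{\Omega_e}{2\pi i}(1+\Lambda_e)e^{-\Lambda_e}\mathcal Z+\cdots.$$

Take $L$ slightly larger than $\ell$, and take logarithms. Then $F$ satisfies (5) in each direction, with one term $e^{-\zeta_e/\hbar}f_e$ for each shortest saddle connection in that direction, where
$$f_e=-\frac{\Omega_e}{2\pi i}\sum_{k\ge0}a_{e,k}(\hbar/\zeta_e)^{k-1}.$$

Let $Q_e$ be the corresponding function in Lemma 2. By that lemma and Theorem A(1), the function $\hat F-\sum Q_e/2\pi i$ is holomorphic in a disc of radius greater than $\ell$. This sum runs over both orientations of each shortest saddle connection.

We have $F_g=\partial_\zeta^{2g-3}\hat F(0)$. Differentiating the integral for $Q_e$ and inserting the expansion of $f_e$ gives
$$\frac{\partial_\zeta^{2g-3}Q_e(0)}{2\pi i}=\frac{\Omega_e}{4\pi^2\zeta_e^{2g-2}}\Big(\sum_{k<N}a_{e,k}\,\Gamma(2g-1-k)+O\big(\Gamma(2g-1-N)\big)\Big).$$
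The series $\mathcal Z$ is invariant under $(\hbar,\alpha)\mapsto(-\hbar,-\alpha)$, so the two orientations contribute equally. This proves the expansion.

Finally, $(e^{P_e}\mathcal Z)(0)=(-1)^{m_e\cdot n_e}\mathcal Z(n_e)$. Hence $a_{e,0}=e^{\pi i(n_e\cdot\Pi n_e+m_e\cdot n_e)}$. ∎
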